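\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\QZ}{\Q_\ell/\Z_\ell}

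\title{\scshape On the conjecture of Kato and Kuzumaki\\ for finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small
\noindent\textbf{Résumé.} Nous démontrons le cas $i=1$ de la conjecture de Kato et Kuzumaki pour les corps non réels de type fini sur $\Q$, ainsi que pour les corps de type fini sur $\Q_p$ ou sur $\C((x_1,\dots,x_m))$.

\medskip
\noindent\textbf{Abstract.} We prove the case $i=1$ of the conjecture of Kato and Kuzumaki for all nonreal finitely generated extensions of $\Q$ and for all finitely generated extensions of $\Q_p$ or of $\C((x_1,\dots,x_m))$. Over $\Q$ and $\Q_p$ we obtain Wittenberg's strong form of the statement, which applies to arbitrary proper schemes. The proofs rest on two local-global principles for norm groups in Milnor $K$-theory, valid in every dimension. As a special case, $\C((x,y))$ is $C_1^1$.
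}

\section*{Introduction}

For a scheme $Z$ of finite type over a field $L$, let $N_q(Z/L)\subset K_q^M(L)$ be the subgroup generated by the norms from the residue fields of the closed points of $Z$, and put
$$Q_q(Z/L)=K_q^M(L)/N_q(Z/L).$$
Following Kato and Kuzumaki \cite{KK}, the field $L$ is called $C_i^q$ if $Q_q(Z/L')=0$ for every finite extension $L'/L$ and every hypersurface $Z\subset\PP^r_{L'}$ of degree $d$ with $d^i\le r$. They conjectured that a perfect field is $C_i^q$ exactly when its cohomological dimension is at most $i+q$. There are counterexamples \cite{Mer,CTM}, but these are very large fields, and the question remains for the fields of arithmetic geometry.

Wittenberg \cite{Wit} proved that $p$-adic fields and totally imaginary number fields are $C_1^1$. He also introduced the \emph{strong} $C_1^q$ property, which asks that $\chi(Z,\mathcal F)$ kill $Q_q(Z/L')$ for every proper $L'$-scheme $Z$ and every coherent sheaf $\mathcal F$ on it. Izquierdo \cite{Izq} derived the result on number fields from a local-global principle for $Q_1$. He also proved the whole conjecture for complex function fields, and showed that $Q_1(Z/\C((x,y)))$ is finite for hypersurfaces of prime degree $d\le r$.

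For the function field of a $p$-adic curve, Izquierdo and Lucchini Arteche \cite{ILA} then proved that $Q_2$ vanishes when $d^2\le r$, and also when $d\le r$ if the curve has a point over an unramified extension. Gambardella \cite{Gam} extended their method to curves over higher local fields. Gambardella and Kartas \cite{GK} proved that $p$-adic fields are strongly $C_1^1$.

Our main result treats every transcendence degree, with the optimal value of $q$. Recall that a field is \emph{nonreal} if $-1$ is a sum of squares in it. A finitely generated extension of $\Q$ has finite cohomological dimension if and only if it is nonreal.

\begin{thmx}\label{A}
Let $K$ be a finitely generated extension of $\Q_p$, or a nonreal finitely generated extension of $\Q$, of transcendence degree $n$. For every proper $K$-scheme $Z$ and every coherent sheaf $\mathcal F$ on $Z$,
$$\chi(Z,\mathcal F)\cdot Q_{n+1}(Z/K)=0.$$
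The field $K$, which has cohomological dimension $n+2$, is $C_1^q$ if and only if $q\ge n+1$.
\end{thmx}

The article has seven sections. The first establishes a local-global principle with respect to valuations of arbitrary rank.

\begin{thmx}\label{B}
Let $R$ be $\Z_p$ or $\kappa[[x_1,\dots,x_m]]$, with $\kappa$ of characteristic $0$ and $m\ge1$. Let $K$ be a finitely generated extension of $\operatorname{Frac}R$, and put $n=\dim R+\operatorname{trdeg}(K/\operatorname{Frac}R)-1$. Let $\cL$ be a set of finite extensions of $K$. Assume that the henselization of $K$ at each valuation dominating $R$ contains a copy of a member of $\cL$. Then $K_n^M(K)$ is generated by the norms from the members of $\cL$.
\end{thmx}

The second section provides two lemmas for checking this hypothesis. In the third, they give the following theorem. The case of $\C((x,y))$ answers a question in \cite[\S7.3]{Wit} and replaces Izquierdo's finiteness statement by vanishing in all degrees.

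\begin{thmx}\label{C}
Let $\kappa$ be algebraically closed of characteristic $0$, and let $K$ be finitely generated of transcendence degree $s$ over $\kappa((x_1,\dots,x_m))$, with $m\ge1$. Then $K$ is $C_1^{m+s-1}$.
\end{thmx}

The fourth section uses Theorem \ref{B} and deeply ramified fields to prove the $p$-primary part of Theorem \ref{A} over $\Q_p$. The fifth treats the other primes, by computing Kato homology on Berkovich spaces. The sixth passes from $\Q_p$ to $\Q$. It also yields the following principle, in which $\Q_p^h$ denotes the henselization of $\Q$ at $p$ and $Q_q$ is extended additively to products of fields.

\begin{thmx}\label{D}
Let $K$ be a nonreal field, finitely generated of transcendence degree $n$ over a number field $k$. Let $Z$ be a projective $k$-scheme containing a geometrically integral closed subscheme. Then restriction induces an isomorphism
$$Q_{n+1}(Z/K)\xrightarrow{\ \sim\ }\bigoplus_p Q_{n+1}(Z/K\otimes_\Q\Q_p^h).$$
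\end{thmx}

For $n=0$, injectivity is Theorem A of \cite{Izq}, which also allows real places and extends a theorem of Kato and Saito \cite{KaS}. We do not settle the conjecture for $i\ge2$. The last section explains what is missing.

\subsection*{Reminders}

Throughout, $\ell$ is a prime. We use resolution of singularities in characteristic $0$, the projection formula for norms, and the Bloch--Kato isomorphism $K_q^M(L)/\ell^\nu\cong H^q(L,\Z/\ell^\nu(q))$, under which norms become corestrictions. A quotient of $K_q^M(L)$ by the norms from a nonempty set of finite extensions has finite exponent. Its vanishing can therefore be checked modulo each $\ell$.

Sets of valuations carry the constructible topology. A finite extension $L/K$ of degree $e$, in characteristic $0$, embeds in the henselization of $K$ at a nontrivial valuation $w$ if and only if
\begin{equation}\label{hensel}
L=K(\theta),\quad\text{where the minimal polynomial of $\theta$ is $\equiv T^{e-1}(T-1)\bmod\m_w$.}
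\end{equation}
This follows from Hensel's lemma and from the Chinese remainder theorem in the integral closure of $\cO_w$. Condition \eqref{hensel} is open in $w$. Hence, by compactness, if all the henselizations of an algebraic extension of $K$ at valuations dominating $R$ contain members of $\cL$, the same holds for some finite subextension.

\section{A local-global principle for valuations}

We prove Theorem \ref{B} by multiplying the entries of a symbol by norms, one after the other. Each step lowers the dimension of the support of the symbol in the closed fibre of a model. For $n=1$ this is close in spirit to the patching method of \cite{HHK}.

\subsection{A moving lemma}

Let $B$ be a regular integral $\Q$-scheme, quasi-projective over a noetherian ring. A finite family of effective divisors on $B$ is \emph{in general position} if, for all $r$, any $r$ of its members meet in codimension at least $r$. This property is preserved if we replace several members by their union, or add the divisor of a general section of a globally generated line bundle.

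\begin{lemma}\label{moving}
Let $(E_1,\dots,E_a,D_1,\dots,D_b)$ be in general position, and let $f_1,\dots,f_q$ be rational functions with divisors in $\sum\Z D_s$. Modulo $\ell$, the symbol $\{f_1,\dots,f_q\}$ is a linear combination of symbols $\{g_1,\dots,g_q\}$ such that $(E_1,\dots,E_a,|\dv g_1|,\dots,|\dv g_q|)$ is in general position.
\end{lemma}

\begin{proof}
We use induction on $q$. Choose a line bundle $A$ such that $A$ and all $A(-D_s)$ are globally generated. Put $t_s=\delta_s\eta_s/\sigma_s$, where $\delta_s$ is the equation of $D_s$, and $\eta_s,\sigma_s$ are general sections of $A(-D_s)$ and $A$. Then $f_1=f\prod t_s^{c_s}$, where $\dv f$ involves only the new general divisors. The induction hypothesis, with $E_{a+1}=|\dv f|$, takes care of $\{f,f_2,\dots,f_q\}$.

It remains to treat $\{t,f_2,\dots,f_q\}$ for $t=t_s=\delta\eta/\sigma$. Take a general section $\beta$ of $A(-D_s)$, and let $H$ be the divisor of $\delta^{\ell-1}\beta^\ell-\eta\sigma^{\ell-1}$. Then take a general section $\tau$ of $A$, and put
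$$t'=\big((\delta\beta/\sigma)^\ell-t\big)(\sigma/\tau)^\ell .$$
The Steinberg relation gives $\{t,t'\}\equiv0 \bmod\ell$, and $\dv t'=D_s+H-\ell\dv\tau$. We may therefore multiply $f_2,\dots,f_q$ by powers of $t'$ so as to remove $D_s$ from their divisors.

To apply the induction hypothesis, we check that the $E_i$, the $D_{s'}$ for $s'\ne s$, and $|\dv t|$, $H$, $\dv\tau$ are in general position. The section $\delta$ is nonzero at the generic points of the intersections of the $E_i$ and $D_{s'}$, so $H$ avoids these points for general $\beta$. At each point of $H\cap|\dv t|$, two of the sections $\delta,\eta,\sigma,\beta$ vanish, which gives the required codimension for intersections involving both. Finally, $\tau$ was chosen last.
\end{proof}

\subsection{Approximation by norms}

Keep the notation of Theorem \ref{B}, and let $\m$ be the maximal ideal of $R$. A \emph{model} is an integral projective $R$-scheme $\cB$ with function field $K$ such that $\m\cO_\cB$ is invertible. Its closed fibre $Y$ has dimension $n$. Put $B=\cB\setminus Y$.

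By compactness, finitely many elements $\theta$ as in \eqref{hensel} serve for all valuations. Choose a model on which the coefficients of their minimal polynomials define morphisms to $\PP^1$. For each $y\in Y$ there is then a field $L_y=K(\theta_y)\in\cL$ such that the minimal polynomial of $\theta_y$ lies in $\cO_{\cB,y}[T]$ and reduces to $T^{e-1}(T-1)$. This remains true on any model dominating $\cB$.

Let $B^\an$ be the space of pairs consisting of a point of $B$ and an absolute value on its residue field, bounded by $1$ on $R$, with $\max_{a\in\m}|a|=1/2$. It is compact for the Berkovich topology. Taking centres defines a map $\red:B^\an\to Y$, under which preimages of open sets are closed.

\begin{lemma}\label{approx}
Let $\Sigma\subset Y$ be finite, let $C_y\subset\red^{-1}(y)$ be compact for $y\in\Sigma$, and put $C=\bigcup C_y$. If $f\in K^\times$ is regular and invertible on $C$, then $f$ is a uniform limit on $C$ of products of norms from members of $\cL$, all regular on $C$.
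\end{lemma}

\begin{proof}
Let $\cO_\Sigma$ be the semilocal ring of $\cB$ at $\Sigma$, and let $\varpi$ generate $\m\cO_\Sigma$. For $z\in\cO_\Sigma$, we have $|z|=1$ on $C_y$ if $z(y)\ne0$, and $\sup_{C_y}|z|<1$ otherwise. For large $M$, the function $\varepsilon=z^M/(z^M+\varpi)$ thus satisfies $|1-\varepsilon|<1$ on $C_y$ in the first case and $|\varepsilon|<1$ in the second. A product of such functions $\varepsilon$ and $1-\varepsilon$ gives $\psi_y$, regular on $C$, with $|\psi_y|=1$ on $C_y$ and $|\psi_y|<1$ on $C\setminus C_y$.

Multiply $\theta_y$ by a unit at $y$ so that its minimal polynomial lies in $\cO_\Sigma[T]$. Put $\theta=(\psi_y\theta_y)^M/\varpi$ with $M$ large. On $C_y$, one root of the characteristic polynomial of $\theta$ has absolute value $2$ and the others have absolute value at most $1/2$. On $C\setminus C_y$, all of them have absolute value at most $1/2$. As $r\to\infty$,
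$$N_{L_y/K}\Big(\frac{1+f\theta^r}{1+\theta^r}\Big)$$
therefore tends uniformly to $f$ on $C_y$ and to $1$ on $C\setminus C_y$. Take the product over $y$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

We show that a symbol $\{f_1,\dots,f_n\}$ is a sum of norms modulo $\ell$. By resolution of singularities and Lemma \ref{moving}, we may assume that $B$ is regular and that the divisors $D_j=|\dv f_j|\subset B$ are in general position. Write $D_I=\bigcap_{j\in I}D_j^\an$, with $D_\emptyset=B^\an$.

\medskip
\noindent\emph{Step 1: shrinking the support.} We construct $g_j\in K^\times$ such that $f_j/g_j$ is a product of norms. Let $S_j\subset B^\an$ be the compact complement of the set where $g_j$ is regular and $|g_j-1|<|\ell|^2/2$. Put $S^j=S_1\cap\dots\cap S_j$ and $S^0=B^\an$. We require that
\begin{equation}\label{inv}
\dim\overline{\red(S^j\cap D_I)}\le n-j-|I|\qquad\text{for all } I\subset\{j+1,\dots,n\}.
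\end{equation}
For $j=0$ this follows from general position.

Assume \eqref{inv} for $j-1$. Let $I\subset\{j+1,\dots,n\}$, and let $y$ be the generic point of a component of $\overline{\red(S^{j-1}\cap D_I)}$ of dimension $n-j-|I|+1$. The set
$$C_{I,y}=S^{j-1}\cap D_I\cap\red^{-1}(y)$$
is the intersection of the compact sets $S^{j-1}\cap D_I\cap\red^{-1}(V)$, where $V$ runs over the open neighbourhoods of $y$. It is thus compact. It misses $D_j^\an$, by \eqref{inv} for $j-1$ and $I\cup\{j\}$.

Lemma \ref{approx} now provides $g_j$ such that $S_j$ misses all the finitely many sets $C_{I,y}$. By compactness, $S^j\cap D_I$ misses $\red^{-1}(V)$ for some neighbourhood $V$ of $y$. This proves \eqref{inv} for $j$.

In the end, $\Sigma=\red(S^n)$ is a finite set of closed points. By the projection formula, it suffices to treat $\alpha=\{g_1,\dots,g_n\}$.

\medskip
\noindent\emph{Step 2: excision.} Let $\varpi$ denote a local generator of $\m\cO_\cB$, and put $z_j=(g_j-1)/(\ell^2\varpi)$. Choose a model $\rho:\cB'\to\cB$ on which, locally, $z_j$ or its inverse is regular for each $j$. Let $Y'$ be its closed fibre, and let $Y_j'\subset Y'$ be the closed set where $z_j$ is not regular.

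Then $\bigcap Y_j'\subset\rho^{-1}(\Sigma)$. Indeed, let $w$ be a valuation centred at $y'\in\bigcap Y_j'$, so that no $z_j$ lies in $\cO_w$. The adjacent primes $\bigcap_r\varpi^r\cO_w\subset\sqrt{\varpi\cO_w}$ define a point of $B^\an$, which lies in $S^n$. Its reduction is closed and specializes to $\rho(y')$, so it equals $\rho(y')$.

For a finite Galois module $M$ over $K$, let $\Psi M$ be the restriction to $Y'$ of the derived direct image of $M$ on $\cB'$. Proper base change gives $H^*(K,M)=H^*(Y',\Psi M)$. The equation
$$\big((1+\ell T)^\ell-1\big)/\ell^2=(g_j-1)/\ell^2$$
defines, near $T=0$, an étale neighbourhood of $Y'\setminus Y_j'$ on which $g_j$ is an $\ell$-th power. So the Kummer class of $g_j$ comes from $H^1_{Y_j'}(Y',\Psi\mu_\ell)$. Taking the cup product, with $\Lambda=\mu_\ell^{\otimes n}$, we find that $\alpha$ comes from
$$\bigoplus_{y\in\Sigma}H^n_{\rho^{-1}(y)}(Y',\Psi\Lambda).$$

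The element $\theta_y$ defines an étale neighbourhood of $y$ with trivial residue extension and function field $L_y$. The trace $\operatorname{Ind}_{L_y}^K\Lambda\to\Lambda$ has a section over $L_y$. By excision, it induces a surjection on $H^n_{\rho^{-1}(y)}(Y',\Psi(-))$. Hence $\alpha$ is a sum of corestrictions from the fields $L_y$. \qed

\section{Leading terms}

In this section $\kappa$ is a field of characteristic $0$ and all valuations are trivial on $\kappa$. A subfield $E_0$ of a valued field $E$ \emph{captures} a set $T\subset E^\times$ if $T\subset E_0^\times(1+\m_E)$. The first lemma follows the method of Denef \cite{Den}.

\begin{lemma}\label{leading}
Let $\cZ\to V$ be a morphism of $\kappa$-schemes of finite type, with $V$ integral. There is a finite set $T\subset\kappa(V)^\times$ with the following property. Let $E\supset\kappa(V)$ be a henselian valued field, and let $E_0\supset\kappa$ be a henselian subfield capturing $T$. If $\cZ(E_0)\to V(E_0)$ is surjective, then the generic fibre of $\cZ$ has an $E$-point.
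\end{lemma}

\begin{proof}
We may assume $V$ affine. Relative quantifier elimination in residue characteristic $0$ \cite{Bas} gives nonzero regular functions $P_1,\dots,P_s$ on $V$, independent of $E$, such that whether a point $b\in V(E)$ lifts to $\cZ(E)$ depends only on the classes of the $P_i(b)$ in $E/(1+\m_E)$.

Choose a smooth projective variety $V'$ and a strict normal crossings divisor $D\subset V'$ such that $V'\setminus D$ is an open subset of $V$ on which the $P_i$ are invertible. Cover $V'$ by finitely many affine charts with étale coordinates in which $D$ is a union of coordinate hyperplanes. Let $T$ consist of these coordinates and of nonzero generators of the coordinate rings of the charts.

The generic point $b\in V(E)$ extends to an $\cO_E$-point of some chart. Its reduction is defined over the residue field of $E_0$. By Hensel's lemma there is an $\cO_{E_0}$-point $b'$ with the same reduction, whose coordinates agree with those of $b$ up to $1+\m_E$. Then $b'\in V(E_0)$ and $P_i(b')\in P_i(b)(1+\m_E)$ for all $i$. Since $b'$ lifts to $\cZ(E)$, so does $b$.
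\end{proof}

\begin{lemma}\label{adapted}
Let $R=\kappa[[x_1,\dots,x_m]]$ with $m\ge0$, let $K$ be finitely generated over $\operatorname{Frac}R$, and put $N=m+\operatorname{trdeg}(K/\operatorname{Frac}R)$. Let $T\subset K^\times$ be finite and $f_1,\dots,f_N\in K^\times$. After multiplying the $f_j$ by suitable $\ell$-th powers, the group $\mathcal M$ that they generate has the following property.

Let $E\supset K$ be henselian for a valuation $w$ dominating $R$. Let $E_0\supset\kappa$ be a relatively algebraically closed subfield of $E$. Assume that $w(\mathcal M)\subset\Q\,w(\mathcal M\cap E_0)$, and that the residue of every element of $\mathcal M$ of value $0$ is algebraic over the residue field of $E_0$. Then $E_0$ captures $T$.
\end{lemma}

\begin{proof}
Choose a regular projective $R$-scheme with function field $K$ on which the divisors of the $f_j$ and of the elements of $T$ are supported on a strict normal crossings divisor. This scheme has dimension $N$. Choose $A$ such that $A$ and $A(-D)$ are very ample for every component $D$ of that divisor. To these components, add $N+1$ general members of $|A|$ and of each $|A(-D)|$. We obtain a family $(D_s)$ in general position.

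Let $\Gamma$ be the lattice of principal divisors in $\bigoplus\Z D_s$. For a point $x$, put $I(x)=\{s:x\in D_s\}$. Since $|I(x)|\le N$, each of our linear systems has a chosen member avoiding $x$. The projection $\Gamma\to\Z^{I(x)}$ is therefore surjective. A coset of $\ell\Gamma^N$ is Zariski dense in $\Gamma_\Q^N$, so we can arrange that the image of $\mathcal M$ spans $\Q^{I(x)}$ for every $x$.

Let $x$ be the centre of $w$. Its closure is a projective $\kappa$-variety. We claim that $\kappa(x)$ is algebraic over the subfield generated over $\kappa$ by the values of those elements of $\mathcal M$ that are units at $x$. Otherwise these are all constant on some irreducible projective curve in $\overline{\{x\}}$ whose generic point $\xi$ satisfies $I(\xi)=I(x)$. This curve meets a chosen member of $|A|$ avoiding $x$, at a point $x'$. Some element of $\mathcal M$ has order $0$ along $D_s$ for $s\in I(x)$, and positive order for $s\in I(x')\setminus I(x)$. It is a unit at $x$ and at $\xi$, and it vanishes at $x'$. This is a contradiction.

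Every $g\in T$ has a positive power in $\mathcal M\cdot\cO_x^\times$. By the claim and the hypotheses, some positive power $g^e$ is the product of an element of $E_0$ and a unit whose residue is algebraic over the residue field of $E_0$. That field is relatively algebraically closed in the residue field of $E$, by Hensel's lemma. So $g^e\in c(1+\m_E)$ with $c\in E_0$. As $1+\m_E$ is divisible, $c$ has an $e$-th root in $g(1+\m_E)$, and this root lies in $E_0$.
\end{proof}

\section{Laurent series fields}

As in \cite{Izq}, we pass to the algebraic closure of the field generated by the entries of a symbol. Here this produces only local points, which suffice by Theorem \ref{B}.

\begin{proof}[Proof of Theorem \ref{C}]
Put $n=m+s-1$, and let $Z\subset\PP^r_K$ be a hypersurface of degree at most $r$. The coefficients of its equation generate the function field of a $\kappa$-variety $V$, over which $Z$ spreads out to a family of hypersurfaces. Let $T$ be given by Lemma \ref{leading}.

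Consider a symbol $\alpha=\{f_1,\dots,f_n\}$. Apply Lemma \ref{adapted} to $f_1,\dots,f_n$ and $f_{n+1}=1$. This does not change $\alpha$ modulo $\ell$. Put $M=\kappa(f_1,\dots,f_n)$.

Let $E$ be the henselization of $K\overline M$ at a valuation dominating $\kappa[[x_1,\dots,x_m]]$, and let $E_0$ be the algebraic closure of $\overline M(f_{n+1})$ in $E$. The field $E_0$ captures $T$, and it is $C_1$ by Tsen's theorem. Hence $Z(E)\ne\emptyset$.

By compactness there is a finite Galois extension $M'/M$ such that $Z$ has a point in each such henselization of $KM'$. Theorem \ref{B} gives $Q_n(Z/KM')=0$. Since $M$ has cohomological dimension at most $n$, the symbol $\alpha$ is a norm from $M'$ modulo $\ell$. Over $K$ it is therefore a norm from $K\otimes_MM'$, which is a product of copies of $KM'$. Thus $Q_n(Z/K)=0$. The same proof applies to the finite extensions of $K$.
\end{proof}

\section{Function fields over $\Q_p$: the prime $p$}

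\subsection{Deeply ramified fields}

Call a valued field $E$ of mixed characteristic $(0,p)$ \emph{deep} if it is henselian and
$$E^\times=E^{\times p}(1+p\cO_E).$$
This is an elementary class. The ultrapower argument in the next proof is due to Jahnke and Kartas \cite{JK}.

\begin{lemma}\label{deepindex}
Let $E$ be deep and let $Z$ be a proper $E$-scheme with $p\nmid\chi(\cO_Z)$. Then $Z$ has a closed point of degree prime to $p$.
\end{lemma}

\begin{proof}
Replace $E$ by an $\aleph_1$-saturated ultrapower, and coarsen the valuation so that its maximal ideal is $\sqrt{(p)}$. The new value group is $p$-divisible and the new residue field is perfect. The valuation is composed of one of residue characteristic $0$ and one of rank $1$, and the latter is spherically complete by saturation. So $E$ is defectless, hence tame. We may further replace $E$ by the fixed field of a $p$-Sylow subgroup of its Galois group. It remains tame and its value group becomes divisible.

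By \cite[Theorem C]{GK}, a tame field with divisible value group is strongly $C_1^0$ if its residue field is. It thus suffices to recall why, over a perfect field of characteristic $p$, Euler characteristics on a proper scheme lie in the ideal of $\Z_{(p)}$ generated by the degrees of its closed points. For an integral scheme $W$ of dimension $d>0$, the direct image of $\cO_W$ under Frobenius has rank $p^d$ and Euler characteristic $\chi(\cO_W)$. So $(p^d-1)\chi(\cO_W)$ is a combination of Euler characteristics of sheaves with smaller support, and we conclude by dévissage.
\end{proof}

We write $\underline a=(a_j)_{j\ge0}$ for a \emph{system of roots} of $a$, meaning that $a_0=a$ and $a_{j+1}^p=a_j$.

\begin{lemma}\label{deeptower}
Let $F$ be a henselian valued extension of $\Q_p$ of rank $1$, algebraic over a subfield $\Q_p(\underline{u}_1,\dots,\underline{u}_r)$. If $a\in F^\times$ is not a $p$-th power, then $F(\underline a)$ is deep for every system of roots $\underline a$.
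\end{lemma}

\begin{proof}
Let $\overline\cO$ be the valuation ring of $\overline F$. We use three known facts.
\begin{itemize}
\item An algebraic extension $F'/F$ with $\Omega_{\overline\cO/\cO_{F'}}=0$ is not discretely valued, and Frobenius is surjective on $\cO_{F'}/p$ \cite[6.6.6]{GR}. Such a field is deep.
\item The module $\Omega_{\overline\cO/\overline\Z_p}$ is torsion-free \cite[6.5.20]{GR}.
\item The module $\Omega_{\overline\Z_p/\Z_p}$ is isomorphic to the quotient of $\overline\Q_p$ by a nonzero fractional ideal. It is generated by the differentials of the roots of unity of $p$-power order \cite{Fon}.
\end{itemize}
After inverting some of them, we may assume that $a$ and the $u_i$ are integral. By the second fact, $\Omega_{\overline\cO/\overline\Z_p}$ embeds in the $\overline F$-vector space spanned by the $du_i/u_i$. The elements
$$du_{i,j}=p^{-j}u_{i,j}\,du_i/u_i$$
generate this space over $\overline\cO$. Hence $M=\Omega_{\overline\cO/\cO_F}$ is a quotient of $\Omega_{\overline\Z_p/\Z_p}\otimes\overline\cO$. In particular $M$ is divisible, and each proper submodule of $M$ is killed by a power of $p$.

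Suppose that $F(\underline a)$ is not deep. Then $M\ne0$ and the $da_j$ generate a proper submodule, killed by some $p^c$. Choose $\sigma\in\operatorname{Gal}(\overline F/F)$ with $\sigma a_1\ne a_1$. Then $\sigma a_j=\zeta_ja_j$ with $\zeta_j$ of order $p^j$. From $a_j\,d\zeta_j=\sigma(da_j)-\zeta_j\,da_j$ we see that $p^ca$ kills every $d\zeta_j$. It therefore kills $M$, which contradicts divisibility.
\end{proof}

\subsection{The $p$-primary part}

\begin{theorem}\label{wild}
Let $K$ be finitely generated of transcendence degree $n$ over $\Q_p$, and let $Z$ be smooth and projective over $K$ with $p\nmid\chi(\cO_Z)$. Then $Q_{n+1}(Z/K)/p=0$.
\end{theorem}

\begin{proof}
Spread $Z$ out to a smooth projective family $\cZ\to V$, with $\Q_p(V)=K$. By Lemma \ref{deepindex} and the compactness theorem of first-order logic, there is a finite set of integers $d$ prime to $p$ such that $\coprod_d\operatorname{Sym}^d_V\cZ\to V$ is surjective on points over every deep field containing $\Q_p$. Let $T$ be given by Lemma \ref{leading} for this morphism.

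Consider a symbol $\{f_0,\dots,f_n\}$. Add $f_0$ to $T$, and put $\epsilon=(-1)^{p-1}$. We may assume that $\epsilon f_1,\dots,\epsilon f_n$ satisfy the conclusion of Lemma \ref{adapted}, with $R=\kappa=\Q_p$ and $\ell=p$. Let $\cL$ be the set of finite extensions $L/K$ such that $f_0\in N_1(Z/L)L^{\times p}$.

\medskip
\noindent\emph{Claim.} Let $K_\infty$ be obtained from $K$ by adjoining systems of roots of $\epsilon f_1,\dots,\epsilon f_n$. The henselization $E$ of $K_\infty$ at any valuation $w$ dominating $\Z_p$ contains a member of $\cL$.

\medskip
Coarsening $w$ only shrinks $E$, so we may assume that $\m_w=\sqrt{(p)}$. Let $w_0$ be the valuation with ring $\cO_w[1/p]$. It is henselian and trivial on $\Q_p$, and $w$ induces a valuation of rank $1$ on its residue field.

In the group $\mathcal M$ of Lemma \ref{adapted}, choose elements $t_i$ whose values form a basis of $\Q\,w_0(\mathcal M)$. Choose also a maximal family of $w_0$-units $u_i\in\mathcal M$ with algebraically independent residues over $\Q_p$. All these have systems of roots in $E$. Let $E_1$ be the algebraic closure in $E$ of the field generated over $\Q_p$ by the $t_i$ and the $u_i$. Then:
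\begin{itemize}
\item $E_1$ captures $T$ for $w_0$, by Lemma \ref{adapted};
\item the group $w_0(E_1^\times)$ is $p$-divisible;
\item the residue field $F$ of $(E_1,w_0)$ satisfies the hypothesis of Lemma \ref{deeptower}.
\end{itemize}
In particular $f_0\in E_1^\times E^{\times p}$ and $E_1^\times/p=F^\times/p$. By Lemma \ref{leading}, if $E_0/E_1$ is algebraic and deep for $w$, then $Z$ has a zero-cycle of degree prime to $p$ over $EE_0$.

If $F^\times=\pm F^{\times p}$, then $E_1$ itself is deep, and the claim follows. Otherwise $E_1^\times/p$ is generated by $w_0$-units $a$ whose residue is not in $\pm F^{\times p}$. For such an $a$, adjoining any system of roots of $\epsilon a$ to $E_1$ gives a deep field, by Lemma \ref{deeptower}. For large $j$, the scheme $Z$ thus has a zero-cycle of degree prime to $p$ over every factor of $E[X]/(X^{p^j}-\epsilon a)$. The norm of $X$ is $a$, so $a\in N_1(Z/E)E^{\times p}$. Hence $f_0\in N_1(Z/E)E^{\times p}$, which proves the claim.

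\medskip
The valuations and the systems of roots range over a compact space. So there is $j\ge1$ such that each factor of
$$K[X_1,\dots,X_n]/(X_1^{p^j}-\epsilon f_1,\dots,X_n^{p^j}-\epsilon f_n)$$
satisfies the hypothesis of Theorem \ref{B} for the members of $\cL$ containing it. The norm of $\{X_1,\dots,X_n\}$ is $\{f_1,\dots,f_n\}$, which is therefore a sum of norms from members of $\cL$. Multiplying by $f_0$ and using the projection formula completes the proof.
\end{proof}

\section{Kato homology and the other primes}

\subsection{Norm groups and joins}

Let $Z\subset\PP^r_K$ be nonempty. The \emph{join} $J^m\subset\PP_K^{m(r+1)-1}$ is the projectivization of the $m$-th power of the affine cone over $Z$. It has a point over a field exactly when $Z$ does, so $N_q(J^m/K)=N_q(Z/K)$. There are linear inclusions $J^m\subset J^{m+1}$. We write $J^\infty$ to indicate a direct limit over $m$.

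If $Z$ has a rational point, then $J^m\to J^{m+1}$ factors through the projective cone over $J^m$. Blowing up the vertex gives the following.
\begin{quote}
$(*)$ There is a $\PP^1$-bundle over $J^m$, mapping to $J^{m+1}$, with two sections. One induces the inclusion, and the other induces a constant map.
\end{quote}

Assume that $K$ has characteristic $0$ and cohomological dimension at most $n+2$. For a $K$-scheme $X$ of finite type, the \emph{Kato complex} has terms
$$C_a(X,\Lambda)=\bigoplus_{x\in X_{(a)}}H^{n+a+2}(K(x),\Lambda(n+a+1)),$$
where $X_{(a)}$ is the set of points of dimension $a$. Its differentials are residue maps. The terms of $C(X,\QZ)$ are divisible, for reasons of cohomological dimension. By Bloch--Kato, its $\ell^\nu$-torsion subcomplex is $C(X,\Z/\ell^\nu)$.

\begin{lemma}\label{kato}
There is a natural isomorphism $Q_{n+1}(Z/K)/\ell^\nu\cong H_1(C(J^\infty,\Z/\ell^\nu))$.
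\end{lemma}

\begin{proof}
Put $\Lambda=\Z/\ell^\nu$. For $f:X\to\operatorname{Spec}K$, put $h_j(X)=H^{n+2-j}(X,f^!\Lambda(n+1))$. The niveau spectral sequence
$$E^1_{a,b}=\bigoplus_{x\in X_{(a)}}H^{n+2+a-b}(K(x),\Lambda(n+1+a))\Longrightarrow h_{a+b}(X)$$
lies in the first quadrant, and its bottom row is $C(X,\Lambda)$. It gives an exact sequence
$$\bigoplus_{x\in X_{(0)}}K^M_{n+1}(K(x))/\ell^\nu\to h_1(X)\to H_1(C(X,\Lambda))\to0 .$$
By $(*)$ over $\overline K$, the geometric étale homology of $J^\infty$ is $\Lambda$ in degree $0$ and vanishes in degree $1$. As $\operatorname{cd}K\le n+2$, the Hochschild--Serre spectral sequence shows that $h_1(J^\infty)\to h_1(\operatorname{Spec}K)=K^M_{n+1}(K)/\ell^\nu$ is an isomorphism.
\end{proof}

\subsection{Comparison with Berkovich spaces}

In the rest of this section, $k$ is either $\Q_p$ with $p\ne\ell$, or $\Q$ with the trivial absolute value. Let $G$ be its absolute Galois group.

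For a separated $k$-scheme $X$ of finite type, let $H_j(X,\Lambda)$ be the étale Borel--Moore homology of $X_{\overline k}$. Let $T_j(X,\Lambda)$ be the Borel--Moore homology of the topological space $X^\an$. Both are defined by duality from cohomology with compact support, and the default coefficients are $\Z_\ell$. There is a natural map $\gamma:H_j(X)\to T_j(X)$, compatible with proper pushforward and localization sequences. We use two known facts.
\begin{itemize}
\item The groups $H^j_c(X^\an,\Z)$ are finitely generated and vanish for $j>\dim X$ \cite{HL}. In particular $T_{\dim X}(X)$ is torsion-free.
\item The map $\gamma$ induces an isomorphism $H_j(X,\Q_\ell)_G\cong T_j(X,\Q_\ell)$ \cite{Ber}.
\end{itemize}
For a function field $L/k$, define $H_j(L)$ and $T_j(L)$ as direct limits over the open subsets of a model. The next proof adapts the Lefschetz argument of Jannsen, Kerz and Saito \cite{Jan,JS,KeS}.

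\begin{proposition}\label{weight}
If $L/k$ has transcendence degree $d$, then $T_j(L)=0$ for $j\ne d$, and $\gamma:H_d(L)\to T_d(L)$ is surjective.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $W$ be a projective strict normal crossings variety of pure dimension $d$, over a field in which $\ell\ne0$. Let $H$ be a union of transversal divisors, one of which is ample. We claim that both sides of
\begin{equation}\label{zar}
H^j_{\rm Zar}(W,H;\Z/\ell)\to H^j_{\text{ét}}(W,H;\Z/\ell)
\end{equation}
vanish for $j<d$, and that the map is injective for $j=d$.

Argue by induction on $d$ and on the numbers of components. Removing a divisor $H_1$ from $H=H_1\cup H'$, while keeping the ample one, gives in both theories an exact sequence
$$0\to H^{d-1}(H_1,H_1\cap H')\to H^d(W,H)\to H^d(W,H').$$
The Mayer--Vietoris sequence treats the components of $W$ in the same way. We are reduced to $W$ smooth and connected, and $H$ smooth and ample. The étale vanishing is then the weak Lefschetz theorem. The Zariski groups vanish if $d\ge2$, because $W$ and $H$ are irreducible. If $d=1$, the only one is $\operatorname{coker}(H^0(W)\to H^0(H))$, which injects. The case $d=0$ is clear.

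For $k=\Q$, the field $L$ has a cofinal system of open sets $U=W\setminus H$ as above, with $W$ smooth. The connected closed strata have contractible analytifications \cite{Thu}, so the left side of \eqref{zar} is $H^j_c(U^\an,\Z/\ell)$. In degree $d$, the right side is $H^d_c(U_{\overline k},\Z/\ell)^G$. The proposition follows by duality and Nakayama's lemma. From now on, $k=\Q_p$.

\medskip
\noindent\emph{Step 2.} Consider pairs $(\mathcal X,\cH)$ consisting of a flat projective $\Z_p$-scheme and a flat closed subscheme. Let $U$ be the generic fibre of $\mathcal X\setminus\cH$, of dimension $d$, and let $(W,H)$ be the reduced special fibres. Let $\Delta_j$ be the homology dual to $R\Gamma_{\rm Zar}(W,H)$.

The adic space of a projective variety is the inverse limit of the special fibres of its models, and constant sheaves have the same cohomology on it as on the Berkovich space. Specialization therefore gives maps $\rho:T_j(U)\to\Delta_j$, compatible with the étale specialization maps. By finite generation, $\rho$ is injective on all sufficiently fine models of a given generic fibre.

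Call the pair \emph{strict} if $\mathcal X$ is regular and $W\cup\cH$ is a strict normal crossings divisor. Suppose that it is strict and that $\cH$ contains a regular ample divisor. By proper base change and absolute purity, the cone of
$$R\Gamma_{\text{ét}}(W,H)\to R\Gamma(k,R\Gamma_c(U_{\overline k}))$$
is an extension of complexes $R\Gamma_{\text{ét}}(W_I,W_I\cap H)[-b]$, with Tate twisted coefficients. Here $W_I$ is an intersection of $b\ge1$ components of $W$, and has dimension $d+1-b$. By weak Lefschetz, this cone lies in degrees $>d$. Thus $H^d_{\text{ét}}(W,H)=H^d_c(U_{\overline k})^G$.

Step 1 now shows that $\Delta_j=0$ for $j\ne d$ and that $\rho\gamma:H_d(U)\to\Delta_d$ is surjective. Deligne's theorem on weights, applied to the strata of $(W,H)$, gives $H^d_{\rm Zar}(W,H;\Q_\ell)=H^d_{\text{ét}}(W,H;\Q_\ell)$. Hence both $\Delta_d\otimes\Q$ and $T_d(U)\otimes\Q$ equal $H_d(U,\Q_\ell)_G$. Since $T_d(U)$ is torsion-free, $\rho$ is bijective and $\gamma$ is surjective in degree $d$.

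\medskip
\noindent\emph{Step 3.} For any strict pair, $\rho$ is bijective in degree $d$ and surjective in all degrees. To see this, add to $\cH$ a transversal hypersurface section, which exists by \cite{Poo}, and let $V\subset U$ be its trace. Compare the localization sequences of $V\subset U$ in the two theories, using Step 2 for $U\setminus V$ and induction on the dimension for $V$. In degree $d$ we conclude from the exact sequence $0\to T_d(U)\to T_d(U\setminus V)\to T_{d-1}(V)$. In degree $j<d$, the map $\Delta_j(V)\to\Delta_j(U)$ is surjective, so even $T_j(V)\to\Delta_j(U)$ is surjective.

\medskip
\noindent\emph{Step 4.} Let $U$ be smooth with function field $L$, and let $z\in T_j(U)$. Choose a pair for $U$ on which $\rho$ is injective. Gabber's theorem \cite[Exposé X, 2.4]{ILO} provides a strict pair and a projective alteration $h:U'\to U$ of degree prime to $\ell$, extending to the pairs.

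The map $h_*:T_j(U')\to T_j(U)$ is surjective. Indeed, after a sequence $U_1\to U$ of blow-ups with smooth centres, the strict transform of $U'$ is finite and flat over $U_1$. The trace makes pushforward along this finite flat map surjective. Moreover $T_j(U_1)=T_j(U)$, because Berkovich projective spaces are contractible.

Write $z=h_*z'$, and take $V\subset U'$ as in Step 3. If $j<d$, then $\rho(z')=\rho(z'')$ for some $z''$ supported on $V$. Injectivity of $\rho$ for $U$ gives $z=h_*z''$, so $z$ vanishes in $T_j(L)$. If $j=d$, the restriction of $z'$ to $U'\setminus V$ lies in the image of $\gamma$. Hence so does the restriction of $z$ to $U\setminus h(V)$.
\end{proof}

Let $\overline C(X)$ be the complex with terms
$$\overline C_a(X)=\bigoplus_{x\in X_{(a)}}H_a(k(x),\QZ)_G=\bigoplus_{x\in X_{(a)}}H^a(k(x)\otimes_k\overline k,\QZ(a))_G .$$

\begin{corollary}\label{compare}
There are natural isomorphisms $H_a(\overline C(X))\cong T_a(X,\QZ)$.
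\end{corollary}

\begin{proof}
The map $H_d(L)_G\to T_d(L)$ is surjective with torsion kernel, so it becomes bijective after tensoring with $\QZ$. Both $H_j(L)$ and $T_j(L)$ vanish for $j<d$. The niveau spectral sequence of $T_*(X,\QZ)$ thus has a single row, which is $\overline C(X)$.
\end{proof}

\subsection{Joins are acyclic}

Let $K/k$ be finitely generated of transcendence degree $n$. For a $K$-scheme $X$ of finite type, define $\overline C(X)$ as the direct limit over its models above the open subsets of a model of $K$. We index this complex by dimension over $K$, which shifts degrees by $n$.

\begin{definition}
A projective $K$-scheme $Z$ satisfies $(F_\ell)$ if it spreads out to a projective family $\cZ\to U$, with $k(U)=K$, having the following property. For each $x\in U^\an$, with completed residue field $\cH(x)$, an $\ell$-Sylow subgroup of the absolute Galois group of $\cH(x)$ fixes a point of the Berkovich space of the geometric fibre over $x$.
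\end{definition}

\begin{lemma}\label{fixed}
Condition $(F_\ell)$ holds in each of the following cases:
\begin{itemize}
\item[(i)] $Z$ is smooth and $\ell\nmid\chi(\cO_Z)$;
\item[(ii)] $k=\Q$, and $Z$ contains the base change of a geometrically integral projective variety over a number field contained in $K$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (ii), the Gauss point of the constant model of that variety is fixed by the whole Galois group.

In case (i), take $\cZ\to U$ smooth. Let $P$ be the Sylow subgroup at $x$, and let $\overline\cO$ be the valuation ring of $\overline{\cH(x)}$. Some connected component $Z'$ of the geometric fibre is stable under $P$ and has $\ell\nmid\chi(\cO_{Z'})$. Consider the flat projective $\overline\cO$-models of its function field that are $P$-equivariant and have smooth generic fibre. They are cofinal among all models. Their special fibres $W$ satisfy $\chi(\cO_W)=\chi(\cO_{Z'})$.

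Each $W$ has a scheme point fixed by $P$. Otherwise, we show by induction on the support that every equivariant coherent sheaf $\mathcal G$ on $W$ has Euler characteristic divisible by $\ell$. After filtering $\mathcal G$, we may assume that its scheme-theoretic support is reduced, with components $W_i$. The kernel and cokernel of $\mathcal G\to\bigoplus\mathcal G|_{W_i}$ have smaller support, and the $W_i$ fall into orbits of size divisible by $\ell$. This completes the induction, and $\mathcal G=\cO_W$ gives a contradiction.

The sets of fixed points are compact in the constructible topology, so their inverse limit is nonempty. An element of it is a $P$-invariant valuation of the function field, extending that of $\overline\cO$. It canonically determines a point of the Berkovich space of $Z'$, which is fixed by $P$.
\end{proof}

\begin{proposition}\label{acyclic}
If $Z$ satisfies $(F_\ell)$, then $H_a(\overline C(J^\infty))=0$ for all $a\ge1$. The same holds for the $\ell^\nu$-torsion subcomplex.
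\end{proposition}

\begin{proof}
We use topological cohomology with coefficients in $\Z/\ell$. Let $f_m:\mathcal J^m\to U$ be the family of joins, and let $x\in U^\an$. The fixed point gives a complete extension $E/\cH(x)$ over which $\cZ_x$ has a rational point, and such that the image $\Gamma$ of $\operatorname{Gal}(\overline E/E)$ in the Galois group of $\cH(x)$ has index prime to $\ell$.

For any projective $\cH(x)$-scheme $X$, the map $H^*(X^\an)\to H^*(X_E^\an)$ is injective. Indeed, let $\overline X{}^\an$ be the geometric Berkovich space, and factor the projection as
$$X_E^\an\to\overline X{}^\an/\Gamma\to X^\an .$$
The second map is injective on cohomology, by a transfer argument. The first has a continuous section. This comes from Poineau's theorem \cite[\S3]{Poi}: over an algebraically closed complete field, the projection from any base extension has a canonical continuous section. Being canonical, that section is Galois equivariant and passes to the quotients.

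Now apply $(*)$ over $E$. Since the Berkovich projective line is contractible, we find that $\mathcal J^m_x\to\mathcal J^{m+1}_x$ induces zero on reduced cohomology.

Let $\mathcal Q_m$ be the cone of $\Z/\ell\to Rf^\an_{m*}\Z/\ell$. It lies in degrees $\ge0$. By topological proper base change, $\mathcal Q_{m+1}\to\mathcal Q_m$ is zero on cohomology sheaves. Hence $H^j_c(U^\an,\mathcal Q_{m+j+1})\to H^j_c(U^\an,\mathcal Q_m)$ is zero. Dually,
$$T_j(\mathcal J^\infty,\Z/\ell)=T_j(U,\Z/\ell)=0\qquad\text{for } j>n .$$
The same vanishing follows with coefficients in $\QZ$. Apply Corollary \ref{compare} and pass to the limit over $U$. The last assertion holds because the terms of $\overline C$ are divisible.
\end{proof}

\begin{corollary}\label{local}
Let $K$ be finitely generated of transcendence degree $n$ over $\Q_p$ or over $\Q_p^h$. Let $\ell$ be any prime, and let $Z$ be smooth and projective over $K$ with $\ell\nmid\chi(\cO_Z)$. Then $Q_{n+1}(Z/K)/\ell=0$.
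\end{corollary}

\begin{proof}
Over $\Q_p$, the case $\ell=p$ is Theorem \ref{wild}. If $\ell\ne p$, the Hochschild--Serre spectral sequence and local duality identify $C(J^m,\QZ)$ with $\overline C(J^m)$. We conclude by Lemmas \ref{kato} and \ref{fixed} and Proposition \ref{acyclic}.

Over $\Q_p^h$, the fraction field of $K\otimes_{\Q_p^h}\Q_p$ is a filtered union of function fields of $K$-varieties with a smooth rational point. Each of these embeds in some $K((t_1))\dots((t_r))$. For proper $Z$ the map $Q_q(Z/K)\to Q_q(Z/K((t)))$ is injective, as one sees by multiplying by $t$ and taking residues. So the result follows from the case of $\Q_p$.
\end{proof}

\section{Finitely generated fields}

\begin{theorem}\label{global}
Let $K$ be a nonreal finitely generated extension of $\Q$ of transcendence degree $n$. Let $Z$ be a projective $K$-scheme satisfying $(F_\ell)$ for the trivial absolute value on $\Q$. For all $\nu$, restriction induces an isomorphism
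$$Q_{n+1}(Z/K)/\ell^\nu\xrightarrow{\ \sim\ }\bigoplus_pQ_{n+1}(Z/K\otimes\Q_p^h)/\ell^\nu .$$
\end{theorem}

\begin{proof}
Let $L$ be a finitely generated extension of $\Q$ of transcendence degree $d$, and put $\Lambda=\QZ$. Jannsen's Hasse principle \cite[Theorem 0.2, Proposition 1.2, Remarks 1.4]{Jan} is the exact sequence
$$0\to H^{d+2}(L,\Lambda(d+1))\to\bigoplus_vH^{d+2}(L\otimes\Q_v^h,\Lambda(d+1))\to H^d(L\otimes\overline\Q,\Lambda(d))_G\to0 .$$
If $L$ is nonreal, the archimedean term vanishes for reasons of cohomological dimension. Applying this to the residue fields of the joins gives an exact sequence of complexes
$$0\to C(J^\infty,\Lambda)\to\bigoplus_pC(J^\infty\otimes\Q_p^h,\Lambda)\to\overline C(J^\infty)\to0 .$$
All terms are divisible, so the sequence remains exact on $\ell^\nu$-torsion. By Proposition \ref{acyclic}, the third complex then has no homology in degrees $1$ and $2$. The first two therefore have the same $H_1$, and Lemma \ref{kato} concludes.
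\end{proof}

Theorem \ref{D} follows from Theorem \ref{global} and Lemma \ref{fixed}(ii).

\begin{proof}[Proof of Theorem \ref{A}]
If $Z$ is smooth and projective with $\ell\nmid\chi(\cO_Z)$, then $Q_{n+1}(Z/K)/\ell=0$. Over $\Q_p$ this is Corollary \ref{local}. Over $\Q$, combine that corollary with Theorem \ref{global} and Lemma \ref{fixed}(i).

In general we may assume $\chi(Z,\mathcal F)\ne0$. Fix $\ell$. By dévissage, Chow's lemma and resolution, $\chi(Z,\mathcal F)$ is an integral combination of numbers $\chi(\cO_{Z'})$, with $Z'$ smooth, projective and mapping to $Z$. For one of them, $\chi(\cO_{Z'})$ is nonzero and its $\ell$-part $d$ divides $\chi(Z,\mathcal F)$.

The Euler characteristic of the structure sheaf of $\operatorname{Sym}^dZ'$ is the coefficient of $t^d$ in $(1-t)^{-\chi(\cO_{Z'})}$. It is congruent to $\chi(\cO_{Z'})/d$ modulo $\ell$, hence prime to $\ell$. The same dévissage then gives a smooth projective $Z''\to\operatorname{Sym}^dZ'$ with $\ell\nmid\chi(\cO_{Z''})$. Wherever $Z''$ has a point, $Z$ has a zero-cycle of degree $d$. So $d\,N_{n+1}(Z''/K)\subset N_{n+1}(Z/K)$, and $d$ kills the $\ell$-primary part of $Q_{n+1}(Z/K)$. This proves the first assertion.

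A hypersurface of degree at most $r$ in $\PP^r$ has $\chi(\cO)=1$. Thus $K$ is $C_1^{n+1}$, and it is $C_1^q$ for $q\ge n+1$ by the projection formula. If $q\le n$, some finite extension $L/K$ carries a symbol $\{a_1,\dots,a_{q+2}\}$ that is nonzero modulo $2$, because $\operatorname{cd}_2K=n+2$. Then $\{a_3,\dots,a_{q+2}\}$ does not lie in $N_q(Z/L)$, where $Z$ is the conic associated with $(a_1,a_2)$.
\end{proof}

\section{Questions}

\begin{question}
Is a nonreal finitely generated extension of $\Q$ of transcendence degree $n$ a $C_i^q$ field whenever $i+q\ge n+2$?
\end{question}

After Theorem \ref{A} and the Bloch--Kato theorem, the remaining cases are those with $q\le n$. Take residues of constant hypersurfaces at a closed point of a model. One finds that each of these cases implies the property $C_i^0$ for some totally imaginary number field. We do not know how to prove that property for any $i$.

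\begin{question}
Is a finitely generated extension of $\Q_p$ of transcendence degree $n$ a $C_2^n$ field for every $n$?
\end{question}

Theorem \ref{B} applies in the required degree. It would be enough to write each symbol of length $n$ as a sum of norms from extensions over all of whose henselizations the given hypersurface has a zero-cycle of degree $1$.

\begin{thebibliography}{CTM04}
\footnotesize
\bibitem[Bas91]{Bas} \c{S}.~Basarab. Relative elimination of quantifiers for Henselian valued fields. \emph{Ann. Pure Appl. Logic} 53, 1991.
\bibitem[Ber00]{Ber} V.~Berkovich. An analog of Tate's conjecture over local and finitely generated fields. \emph{Int. Math. Res. Not.}, 2000.
\bibitem[CTM04]{CTM} J.-L.~Colliot-Thélène and D.~Madore. Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un. \emph{J. Inst. Math. Jussieu} 3, 2004.
\bibitem[Den16]{Den} J.~Denef. Geometric proofs of theorems of Ax--Kochen and Er\v{s}ov. \emph{Amer. J. Math.} 138, 2016.
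\bibitem[Fon82]{Fon} J.-M.~Fontaine. Formes différentielles et modules de Tate des variétés abéliennes sur les corps locaux. \emph{Invent. Math.} 65, 1982.
\bibitem[Gam25]{Gam} F.~Gambardella. Kato--Kuzumaki's properties for function fields over higher local fields. arXiv:2504.13100.
\bibitem[GK26]{GK} F.~Gambardella and K.~Kartas. Transfer principles and the Kato--Kuzumaki conjecture. arXiv:2603.01815.
\bibitem[GR03]{GR} O.~Gabber and L.~Ramero. \emph{Almost ring theory}. Lecture Notes in Math. 1800, 2003.
\bibitem[HHK14]{HHK} D.~Harbater, J.~Hartmann and D.~Krashen. Local-global principles for Galois cohomology. \emph{Comment. Math. Helv.} 89, 2014.
\bibitem[HL16]{HL} E.~Hrushovski and F.~Loeser. \emph{Non-archimedean tame topology and stably dominated types}. Ann. of Math. Studies 192, 2016.
\bibitem[ILA24]{ILA} D.~Izquierdo and G.~Lucchini Arteche. On Kato and Kuzumaki's properties for the Milnor $K_2$ of function fields of $p$-adic curves. \emph{Algebra Number Theory} 18, 2024.
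\bibitem[ILO14]{ILO} L.~Illusie, Y.~Laszlo and F.~Orgogozo (eds.). \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents}. Astérisque 363--364, 2014.
\bibitem[Izq17]{Izq} D.~Izquierdo. Autour d'une conjecture de Kato et Kuzumaki. arXiv:1704.00672. Revised version: \emph{Algebra Number Theory} 12, 2018.
\bibitem[Jan16]{Jan} U.~Jannsen. Hasse principles for higher-dimensional fields. \emph{Ann. of Math.} 183, 2016. Numbering as in arXiv:0910.2803.
\bibitem[JK25]{JK} F.~Jahnke and K.~Kartas. Beyond the Fontaine--Wintenberger theorem. \emph{J. Amer. Math. Soc.} 38, 2025.
\bibitem[JS09]{JS} U.~Jannsen and S.~Saito. Kato conjecture and motivic cohomology over finite fields. arXiv:0910.2815.
\bibitem[KK86]{KK} K.~Kato and T.~Kuzumaki. The dimension of fields and algebraic $K$-theory. \emph{J. Number Theory} 24, 1986.
\bibitem[KS83]{KaS} K.~Kato and S.~Saito. Unramified class field theory of arithmetical surfaces. \emph{Ann. of Math.} 118, 1983.
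\bibitem[KS12]{KeS} M.~Kerz and S.~Saito. Cohomological Hasse principle and motivic cohomology for arithmetic schemes. \emph{Publ. Math. IHÉS} 115, 2012.
\bibitem[Mer91]{Mer} A.~Merkurjev. Simple algebras and quadratic forms. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 55, 1991.
\bibitem[Poi13]{Poi} J.~Poineau. Les espaces de Berkovich sont angéliques. \emph{Bull. Soc. Math. France} 141, 2013.
\bibitem[Poo04]{Poo} B.~Poonen. Bertini theorems over finite fields. \emph{Ann. of Math.} 160, 2004.
\bibitem[Thu07]{Thu} A.~Thuillier. Géométrie toroïdale et géométrie analytique non archimédienne. \emph{Manuscripta Math.} 123, 2007.
\bibitem[Wit15]{Wit} O.~Wittenberg. Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano. \emph{Duke Math. J.} 164, 2015.
\end{thebibliography}
\end{document}
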